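\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,bbm}
\def\bbe{\mathbb E}
\def\bbp{\mathbb P}
\def\bbr{\mathbb R}
\def\bbone{{\mathbbm 1}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On the Densities of Multivariate Self-Decomposable Laws\\ and Stable Approximation in Relative Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to multiplicative constants and on the whole of $\bbr^d$, the density of every stable law whose spectral measure is not carried by a closed half-space. This covers all non-degenerate symmetric stable laws, however singular their spectral measure, and it extends to self-decomposable laws with doubling tails. The density is comparable to the law of a sum of exactly $d$ jumps, read at unit scale. Two applications follow. First, for summands whose density is dominated by the stable one, we give a necessary and sufficient condition for the stable limit theorem to hold in uniform relative error, and we identify the exact rate. Second, we prove a conjecture of Kassmann, Kim and Kumagai: a symmetric jump process whose jump kernel is comparable to a non-degenerate stable one has a heat kernel comparable to the stable heat kernel.
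\end{abstract}

\section{Introduction}
In \cite{AH19}, Arras and Houdr\'e set up Stein's method for multivariate self-decomposable laws without first moment, and they studied the non-local Dirichlet forms attached to stable laws. The purpose of such a theory is quantitative approximation by heavy-tailed laws. Rates in the stable limit theorem are now available in Wasserstein-type distances \cite{CNXY,Ar23,ACDH}, in total variation \cite{LXY} and in relative entropy \cite{Ent}. All these distances average the error, so they give no relative control on very rare events. To go further, one needs pointwise information on the target density. The same need appears in the analysis of the operators attached to a stable law \cite{AH22}, where the logarithmic derivative of the density enters.

For a general spectral measure, this information has been missing. The study of multivariate stable densities at infinity goes back to Pruitt and Taylor \cite{PT}. Upper bounds in terms of the regularity of the spectral measure were obtained in \cite{GH,BS,W,KS}. Watanabe \cite{W} also proved lower bounds, and sharp orders are known for special classes, such as spectral measures with finite support or with a bounded density \cite{Hi,W}. These works show that the decay depends on the direction in an irregular way. To our knowledge, no two-sided estimate valid for an arbitrary spectral measure was known, even in the symmetric case.

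Our main result, Theorem \ref{thm:main}, is such an estimate. Let $p$ be an $\alpha$-stable density on $\bbr^d$ whose spectral measure $\sigma$ is not carried by a closed half-space. Then
\begin{align}\label{eq:intro}
p(x)\asymp \bbp\left(\|R_1\Theta_1+\dots+R_d\Theta_d-x\|<1\right),\quad x\in\bbr^d,
\end{align}
where all the variables are independent, the $\Theta_j$ have law proportional to $\sigma$, and the $R_j$ have density proportional to $1\wedge r^{-1-\alpha}$. Moreover, every derivative of $p$ is bounded by a multiple of $p$. Separating small from large jumps, and counting the jumps needed to reach a point, are classical ideas (see, e.g., \cite{Pi,Hi,W,BS}). The new ingredient is an inequality between measures, Theorem \ref{thm:sat}: the law of $d+1$ jumps is dominated by a multiple of the law of $d$ jumps.

The first application concerns the limit theorem. Theorem \ref{thm:clt} characterizes, under a domination assumption, when the ratio of the density of a normalized sum to $p$ tends to $1$ uniformly on $\bbr^d$. It also shows that, to first order, the error equals $n$ times the error made by exchanging a single summand. For Pareto summands with an arbitrary admissible spectral measure, this gives the optimal rate $n^{-\min(1,(2-\alpha)/\alpha)}$ for the relative error on all Borel sets, and its square for the relative entropy. The closest precedents are the univariate leading-term bounds of Hall \cite{Ha}, the entropic stable limit theorem of \cite{BCG13}, and the Gaussian theory in R\'enyi divergence of \cite{BCG19}.

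The second application concerns Dirichlet forms. A symmetric jump kernel comparable to the rotationally invariant stable one produces a comparable heat kernel \cite{BL,CK}. Kassmann, Kim and Kumagai \cite{KKK} proved the same for the stable process with independent coordinates, and they conjectured it for every non-degenerate symmetric stable process. Theorem \ref{thm:kkk} proves this conjecture.

The paper is organized as follows. Section \ref{sec:prel} fixes the notation and proves the convolution inequality. Section \ref{sec:dens} contains the density estimates and their consequence for the Stein equation. Section \ref{sec:clt} treats the limit theorem and Section \ref{sec:forms} the heat kernels. Three technical lemmas are proved in the appendix.

\section{Notations and Preliminaries}\label{sec:prel}
We write $\|\cdot\|$ and $\langle\cdot;\cdot\rangle$ for the Euclidean norm and inner product, and $B(x,r)$ for open balls. The letters $c,C$ denote positive constants which may change from line to line and may depend on the laws under study. We write $f\asymp g$ if $cg\le f\le Cg$. Inequalities between measures hold on all Borel sets, densities are identified with measures, and $\rho^{*0}$ is the Dirac mass at the origin. For $R\ge0$, $\rho^R$ is the restriction of $\rho$ to $\{\|u\|>R\}$.

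Let $\mu$ be a self-decomposable (SD) law on $\bbr^d$ without Gaussian component. Its characteristic function is (see \cite{S})
\begin{align*}
\varphi(\xi)=\exp\left(i\langle b;\xi\rangle+\int_{\bbr^d}\left(e^{i\langle \xi;u\rangle}-1-i\langle\xi;u\rangle\bbone_{\|u\|\le1}\right)\nu(du)\right),\quad \nu(du)=\frac{k_x(r)}{r}\,dr\,\sigma(dx).
\end{align*}
Here $u=rx$, $\sigma$ is a finite measure on $\mathbb S^{d-1}$, and $k_x(r)\geq 0$ is non-increasing in $r>0$. Let $\mu_t$ be the law with characteristic function $\varphi^t$. Its density, when it exists, is $p_t$, and $p=p_1$. We use three conditions.
\begin{itemize}
\item[(D)] There is $\beta\ge1$ such that $k_x(r)\le 2^{\beta-1}k_x(2r)$ for all $r\ge1$ and all $x$.
\item[(S)] The measure $k_x(1)\sigma(dx)$ charges every open half-space $\{\langle x;\theta\rangle>0\}$, $\theta\ne0$.
\item[(R)] $|\varphi(\xi)|$ decays faster than every power of $\|\xi\|$.
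\end{itemize}
An $\alpha$-stable law, $\alpha\in(0,2)$, has $k_x(r)=r^{-\alpha}$. It satisfies (D) with $\beta=1+\alpha$. For such a law (S) implies (R), since then $|\varphi(\xi)|\le \exp(-c\|\xi\|^\alpha)$, and if $\sigma$ is symmetric (S) just means non-degeneracy. The law is strictly stable if $p_t(x)=t^{-d/\alpha}p(t^{-1/\alpha}x)$. For $\alpha\neq 1$ this holds after a translation, and for $\alpha=1$ it means that $\int x\,\sigma(dx)=0$.

The large jumps are described by the measure
\begin{align*}
m(du)=w_x(r)\,dr\,\sigma(dx),\qquad w_x(r)=\frac{k_x(r\vee1)}{r\vee 1},\quad r\geq 0.
\end{align*}
By the monotonicity of $k_x$, $m$ is finite, $m\le\nu$, and $\nu-m$ is carried by the closed unit ball. Hence
\begin{align}\label{eq:split}
\mu_t=e^{-tm(\bbr^d)}\,\gamma_t*\sum_{k\ge0}\frac{t^k}{k!}m^{*k},
\end{align}
where $(\gamma_t)_{t>0}$ is a convolution semigroup with L\'evy measure $\nu-m$. Under (D),
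\begin{align}\label{eq:doubling}
w_x(t)\le2^\beta w_x(s)\quad\text{for } 0\le s\le 2t,\qquad w_x(r)\ge 2^{-\beta}k_x(1)(1+r)^{-\beta}.
\end{align}
We set $N=d\beta$. Everything below rests on the next inequality. Its proof turns the elimination step of Carath\'eodory's theorem into a change of variables.

\begin{thm}\label{thm:sat}
Assume (D). Then, for all $R\ge0$,
\begin{align}\label{eq:sat}
(m^R)^{*(d+1)}\le (d+1)\,2^{N}\,m^R(\bbr^d)\;m^{*d}.
\end{align}
In particular, $m^{*k}\le C_0^{k-d}m^{*d}$ for all $k\ge d$, where $C_0=(d+1)2^Nm(\bbr^d)$.
\end{thm}

\begin{proof}
Fix a Borel function $h\geq 0$ and directions $x_0,\dots,x_d\in\mathbb S^{d-1}$. These directions are linearly dependent, so $\sum_i c_ix_i=0$ for some non-zero $(c_0,\dots,c_d)$. For each $j$ with $c_j\ne0$, let
\begin{align*}
\Omega_j=\left\{t\in(R,+\infty)^{d+1}:\ |c_i|/t_i\le |c_j|/t_j\ \text{ for all } i\right\}.
\end{align*}
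These sets cover $(R,+\infty)^{d+1}$. For $t\in\Omega_j$ and $i\ne j$, put $s_i=t_i-c_it_j/c_j$. Then
\begin{align*}
0\le s_i\le 2t_i,\qquad \sum_{i\ne j}s_ix_i=\sum_{i=0}^dt_ix_i.
\end{align*}
The map $t\mapsto(t_j,(s_i)_{i\ne j})$ is a linear shear, so it preserves Lebesgue measure. By \eqref{eq:doubling},
\begin{align*}
\int_{\Omega_j}h\Big(\sum_it_ix_i\Big)\prod_iw_{x_i}(t_i)\,dt\le 2^{N}\int_R^{+\infty}w_{x_j}(r)dr\int_{[0,+\infty)^d}h\Big(\sum_{i\ne j}s_ix_i\Big)\prod_{i\ne j}w_{x_i}(s_i)\,ds.
\end{align*}
Thus the integral over $(R,+\infty)^{d+1}$ is at most the sum of the right-hand sides over all $j\in\{0,\dots,d\}$. This bound no longer involves the $c_i$. Integrating it against $\sigma^{\otimes(d+1)}$ gives \eqref{eq:sat}. The last assertion follows by induction from the case $R=0$.
\end{proof}

\section{Two-Sided Estimates for Self-Decomposable Densities}\label{sec:dens}
Let $H(x)=m^{*d}(B(x,1))$. In the stable case, $H$ is a constant multiple of the right-hand side of \eqref{eq:intro}. We first show that the mass of $m^{*d}$ cannot vary abruptly from one ball to another.

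\begin{lem}\label{lem:mod}
Assume (D) and (S). For every integer $k\ge0$ and every $r\in(0,1]$, there is $C_{k,r}$ such that
\begin{align}\label{eq:mod}
m^{*k}(B(x,1))\le C_{k,r}(1+\|y\|)^N\,m^{*d}(B(x+y,r)),\quad x,y\in\bbr^d.
\end{align}
\end{lem}

\begin{proof}
By (S), the origin is interior to the convex hull of the support of $k_x(1)\sigma(dx)$. So this support contains points $x_1,\dots,x_L$, with $L>d$, whose convex hull contains a ball $B(0,2\varrho)$. For $c>0$ small enough, each set $U_l=\{x:\|x-x_l\|<\varrho,\ k_x(1)\ge c\}$ has positive $\sigma$-measure.

Let $\theta_l\in U_l$, $1\le l\le L$. Comparing support functions shows that the convex hull of the $\theta_l$ contains $B(0,\varrho)$. Every boundary point of this polytope is a convex combination of at most $d$ of the $\theta_l$. Hence any $y\in\bbr^d$ can be written $y=\sum_l\tau_l\theta_l$, with $0\le\tau_l\le\|y\|/\varrho$ and at most $d$ non-zero coefficients. If $t_l\in(\tau_l,\tau_l+r/(2L))$ for all $l$, then $\sum_lt_l\theta_l\in B(y,r/2)$. Integrating first in the radii, using \eqref{eq:doubling}, and then in the directions gives
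\begin{align*}
m^{*L}(B(y,r/2))\ge c_r(1+\|y\|)^{-N}.
\end{align*}
For $z\in B(x,1)$, Theorem \ref{thm:sat} now yields
\begin{align*}
C_0^{k+L-d}\,m^{*d}(B(x+y,r))&\ge m^{*k}(B(z,r/2))\;m^{*L}(B(x+y-z,r/2))\\
&\ge c_r(2+\|y\|)^{-N}m^{*k}(B(z,r/2)).
\end{align*}
It remains to cover $B(x,1)$ by such balls $B(z,r/2)$, in a number depending only on $r$ and $d$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\mu$ be an SD law satisfying (D), and let $T\ge1$. The following estimates hold uniformly in $t\in[1/T,T]$.
\begin{itemize}
\item[(i)] As measures, $\mu_t\asymp\gamma_t*\sum_{k=0}^dm^{*k}$.
\item[(ii)] If (S) and (R) also hold, then $p_t$ is smooth and positive and, for all $x,y\in\bbr^d$ and $j\ge1$,
\begin{align}
p_t(x)&\asymp m^{*d}(B(x,1)),\label{eq:main}\\
\|\mathbf D^jp_t(x)\|&\le C_j\,p_t(x),\label{eq:der}\\
p_t(x+y)&\le C(1+\|y\|)^{N}p_t(x),\label{eq:harnack}
\end{align}
where $\mathbf D^j$ is the derivative of order $j$. Moreover, $m*p\le Cp$.
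\end{itemize}
In particular, (ii) holds with $N=d(1+\alpha)$ for every $\alpha$-stable law satisfying (S).
\end{thm}

\begin{proof}
Part (i) follows from \eqref{eq:split} and Theorem \ref{thm:sat}. Together with Theorem \ref{thm:sat}, it also gives $m*\mu\le C\mu$.

For (ii), write the characteristic function of $\gamma_t$ as $e^{t\psi}$. Since $\nu-m$ has bounded support, $\psi$ is smooth and all its derivatives grow at most polynomially. Also $|e^{t\psi}|\le e^{2tm(\bbr^d)}|\varphi|^t$. By (R), $\gamma_t$ therefore has a density $g_t$ in the Schwartz space, with seminorms bounded uniformly in $t\in[1/T,T]$.

Cover $\bbr^d$ by the balls $B(z,1)$, $z\in d^{-1/2}\mathbb Z^d$. For $k\le d$ and $j\ge0$, Lemma \ref{lem:mod} gives
\begin{align*}
\left(\|\mathbf D^jg_t\|*m^{*k}\right)(x)\le C\sum_z(1+\|z\|)^{-N-d-1}m^{*k}(B(x-z,1))\le CH(x).
\end{align*}
By \eqref{eq:split} and Theorem \ref{thm:sat}, it follows that $\|\mathbf D^jp_t\|\le C_jH$ for all $j\ge0$.

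Conversely, the probability densities $g_t$ are uniformly tight and uniformly Lipschitz. So $g_t\ge c$ on some ball $B(z_t,r)$ with $\|z_t\|\le C$, where $c$, $r$ and $C$ do not depend on $t$. Keeping only the term $k=d$ in \eqref{eq:split} and using Lemma \ref{lem:mod},
\begin{align*}
p_t(x)\ge c\,m^{*d}(B(x-z_t,r))\ge cH(x).
\end{align*}
This proves \eqref{eq:main} and \eqref{eq:der}. Finally, \eqref{eq:harnack} is \eqref{eq:mod} with $k=d$ and $r=1$, and it forces $p_t$ to be positive.
\end{proof}

\begin{rem}\label{rem:sharp}
(i) Neither the number $d$ of jumps nor the exponent $d(1+\alpha)$ can be lowered. For independent symmetric stable coordinates, $d-1$ jumps stay in the coordinate hyperplanes, while $p$ decays like $\|x\|^{-d(1+\alpha)}$ along the diagonal.\\
(ii) For stable laws, (S) is necessary for \eqref{eq:harnack}. If (S) fails, some projection of $\mu$ has no positive jumps, so its right tail has all exponential moments. This is incompatible with a polynomial lower bound on $p$. Only part (i) of the theorem applies to such laws.\\
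(iii) By \eqref{eq:main}, two stable laws satisfying (S), with the same index and comparable spectral measures, have comparable densities.
\end{rem}

For a strictly stable $Z\sim\mu$, the Stein equation is solved in \cite{AH19} by $f_h=-\int_0^{+\infty}(P^\nu_th-\bbe h(Z))\,dt$, where $P^\nu_th(x)=\bbe h(e^{-t}x+(1-e^{-\alpha t})^{1/\alpha}Z)$. The bound \eqref{eq:der} gives pointwise smoothing estimates for this semigroup.

\begin{cor}
Let $\mu$ be strictly $\alpha$-stable and satisfy (S). For all bounded Borel $h$, $j\geq 1$ and $t>0$,
\begin{align*}
\|\mathbf D^jP^\nu_th\|\le C_j\,e^{-jt}(1-e^{-\alpha t})^{-j/\alpha}\,P^\nu_t|h|.
\end{align*}
If $\alpha>1$, then $\|\nabla f_h\|_{L^q(\mu)}\le C\|h\|_{L^q(\mu)}$ for all $q\in[1,+\infty]$, with $C$ independent of $q$.
\end{cor}

\begin{proof}
Differentiate $P_t^\nu h(x)=\int h(y)p_s(y-e^{-t}x)dy$, where $s=1-e^{-\alpha t}$. By \eqref{eq:der} and scaling, $\|\mathbf D^jp_s\|\le C_js^{-j/\alpha}p_s$, which gives the first bound. The second follows by integrating in $t$, since $P_t^\nu$ is a contraction of $L^q(\mu)$.
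\end{proof}

\section{The Stable Limit Theorem in Relative Error}\label{sec:clt}
In this section, $\mu$ is strictly $\alpha$-stable, $\alpha\in(0,2)$, and satisfies (S). Let $S_n$ be the sum of $n$ independent random vectors with common density $f$. Set
\begin{align*}
\varepsilon_n=\left\|\frac{f^{*n}}{p_n}-1\right\|_\infty,\qquad \delta_n=n\left\|\frac{f*\mu_{n-1}}{p_n}-1\right\|_\infty,
\end{align*}
where $\|\cdot\|_\infty$ is the essential supremum. By scaling, $\varepsilon_n$ is the smallest number such that
\begin{align*}
\left|\bbp(n^{-1/\alpha}S_n\in E)-\mu(E)\right|\le\varepsilon_n\,\mu(E)\quad\text{for all Borel sets }E.
\end{align*}
So the total variation distance is at most $\varepsilon_n$. The relative entropy, being bounded by the $\chi^2$-divergence, is at most $\varepsilon_n^2$. The discrepancy $\delta_n$ involves a single summand. We assume that
\begin{align}\label{eq:dom}
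f\le Kp\quad\text{for some }K\geq 1.
\end{align}
This says that $\varepsilon_1<+\infty$. If $\varepsilon_n$ is finite for some $n$, then \eqref{eq:dom} holds after grouping the summands in blocks of $n$.

For a finite signed measure $\rho$, let
\begin{align*}
\|\rho\|_*=\sup_x\frac{(|\rho|*p)(x)}{p(x)}.
\end{align*}
This norm is monotone in $|\rho|$ and submultiplicative under convolution. By Theorem \ref{thm:main},
\begin{align}\label{eq:norm}
\|m\|_*<+\infty,\qquad \|\rho\|_*\le C\int(1+\|u\|)^N|\rho|(du).
\end{align}
We first show that the domination \eqref{eq:dom} propagates uniformly in $n$.

\begin{prop}\label{prop:dom}
Assume \eqref{eq:dom}, and assume that $n^{-1/\alpha}S_n$ converges in distribution to $\mu$. Then $\sup_n\varepsilon_n<+\infty$ and $\int|f^{*n}-p_n|\to0$. Consequently, the R\'enyi divergence of $n^{-1/\alpha}S_n$ from $\mu$ tends to $0$ for every finite order.
\end{prop}

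\begin{proof}
Let $b_n=n^{1/\alpha}$, and let $\hat f$ be the characteristic function of $f$.

\textit{Step 1: Gnedenko's local limit argument.} We have $\hat f(\xi/b_n)^n\to\varphi(\xi)$ locally uniformly. Applied on the annulus $1\le\|\xi\|\le2^{1/\alpha}$, this gives $|\hat f(\theta)|\le\exp(-c\|\theta\|^\alpha)$ for $\|\theta\|\le\theta_0$, for some $\theta_0>0$. Since $f$ is a bounded density, $\hat f\in L^2$ and $\sup_{\|\theta\|\ge\theta_0}|\hat f(\theta)|<1$. Hence $\hat f(\cdot/b_n)^n\to\varphi$ in $L^1$. So the densities of $S_n/b_n$ are uniformly bounded and converge to $p$ uniformly. By Scheff\'e's lemma they also converge in $L^1$.

\textit{Step 2: small summands.} Write the density of $S_1/b_n$ as $A+B$, with $A$ carried by $\{\|u\|\le1\}$ and $B$ by the complement. Then $A+B\le Kp_{1/n}$, and Lemma \ref{lem:small} gives $\|B\|_*\le C/n$. Since $\mu(\|u\|>r)\le Cr^{-\alpha}$, we also have $\int B+\int\|u\|^2A(u)du\le C/n$.

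For each $\xi$, the sequence $n(\hat f(\xi/b_n)-1)$ converges. Taking imaginary parts and using the previous bound gives $\|\int uA(u)du\|\le C/n$. As $e^y\le1+y+y^2$ for $|y|\le1$, it follows that $\int e^{\langle\zeta;u\rangle}A(u)du\le1+C/n$ for $\|\zeta\|\le1$. Thus
\begin{align*}
\int_{\|u\|\geq r}A^{*j}(u)du\le Ce^{-r/\sqrt d},\quad 1\le j\le n.
\end{align*}
By Step 1, $A^{*j}\le C$ for $n/6\le j\le n$. Now let $n\ge4$ and $n/2\le j\le n$, and write $A^{*j}=A^{*\lfloor j/2\rfloor}*A^{*\lceil j/2\rceil}$. In this convolution at a point $x$, one of the two arguments has norm at least $\|x\|/2$. Hence, by \eqref{eq:harnack},
\begin{align*}
A^{*j}(x)\le Ce^{-\|x\|/(2\sqrt d)}\le Cp(x).
\end{align*}

\textit{Step 3: large summands.} The density of $S_n/b_n$ is $\sum_k\binom nkA^{*(n-k)}*B^{*k}$. By Step 2, the terms with $k\le n/2$ add up to at most $C\sum_k(n\|B\|_*)^kp/k!\le Cp$. For $k>n/2$, keep $l=\lfloor n/2\rfloor$ factors $B$ and bound each other factor by $Kp_{1/n}$. Since $p_{1-l/n}\le Cp$ by \eqref{eq:main}, these terms add up to at most $C(2K)^n(C/n)^lp\le Cp$. This proves that $\sup_n\varepsilon_n<+\infty$. The density ratio is bounded and tends to $1$ in $L^1(\mu)$, hence in every $L^q(\mu)$ with $q<+\infty$.
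\end{proof}

Call a positive sequence $(r_n)$ \emph{regular} if $\max(r_{\lfloor n/2\rfloor},r_{\lceil n/2\rceil})\le Cr_n$ for $n\geq 2$. All the sequences $n^{-a}(\log (n+1))^{a'}$ are regular.

\begin{thm}\label{thm:clt}
Assume \eqref{eq:dom}. Then $\varepsilon_n\to0$ if and only if $\delta_n\to0$. When this holds, for every regular sequence $(r_n)$, $\varepsilon_n=O(r_n)$ if and only if $\delta_n=O(r_n)$, and in that case
\begin{align}\label{eq:lead}
\left\|\frac{f^{*n}-p_n-n(f-p)*\mu_{n-1}}{p_n}\right\|_\infty=o(r_n),\qquad\text{so that}\quad \varepsilon_n=\delta_n+o(r_n).
\end{align}
\end{thm}

\begin{proof}
The algebra is that of the classical method of compositions (see, e.g., \cite{CW}). Write $[g]_n=\|g/p_n\|_\infty$, so that $[g*h]_{k+l}\le[g]_k[h]_l$ and $[p_n]_n=1$. Put
\begin{align*}
a_n=f^{*n}-p_n,\qquad e_n=[a_1*\mu_{n-1}]_n=\frac{\delta_n}n,\qquad \bar\varepsilon_k=\frac1k\sum_{j=1}^{k-1}\varepsilon_j.
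\end{align*}
The sequence $(e_n)$ is non-increasing, and all these quantities are finite by \eqref{eq:dom}. Telescoping gives
\begin{align*}
a_k=\sum_{j=0}^{k-1}a_1*f^{*j}*\mu_{k-1-j}=k\,a_1*\mu_{k-1}+\sum_{j=1}^{k-1}a_j*a_1*\mu_{k-1-j}.
\end{align*}
Hence, for $k,l\ge1$,
\begin{align}\label{eq:tele}
[a_k*p_l-k\,a_1*\mu_{k+l-1}]_{k+l}\le k\,e_l\,\bar\varepsilon_k.
\end{align}

\textit{Step 1: necessity.} Take $k=\lfloor n/2\rfloor$ and $l=\lceil n/2\rceil$. By \eqref{eq:tele}, $ke_n\le\varepsilon_k+ke_l\bar\varepsilon_k$, so
\begin{align*}
\delta_n\le3\varepsilon_k+2\bar\varepsilon_k\delta_l.
\end{align*}
If $\varepsilon_n\to0$, then $\bar\varepsilon_n\to0$. Lemma \ref{lem:rec}, applied with the constant sequence, shows that $\delta_n\to0$. The same lemma shows that $\varepsilon_n=O(r_n)$ implies $\delta_n=O(r_n)$.

\textit{Step 2: sufficiency.} Assume that $\delta_n\to0$. Since $\int|a_1*\mu_{n-1}|\le e_n$, we have $|\hat f-\varphi|\,|\varphi|^{n-1}\le e_n$. At the point $n^{-1/\alpha}\xi$, this gives $|\hat f(n^{-1/\alpha}\xi)^n-\varphi(\xi)|\le\delta_n/|\varphi(\xi)|$. So Proposition \ref{prop:dom} applies: $K'=1+\sup_n\varepsilon_n$ is finite and $\int|a_n|\to0$.

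Split $n=n_1+\dots+n_{d+2}$ into parts differing by at most one, and expand
\begin{align*}
a_n=(p_{n_1}+a_{n_1})*\dots*(p_{n_{d+2}}+a_{n_{d+2}})-p_n.
\end{align*}
Every term other than $a_{n_1}*\dots*a_{n_{d+2}}$ contains a factor $a_{n_i}*p_{n_j}$. By \eqref{eq:tele},
\begin{align*}
[a_{n_i}*p_{n_j}]_{n_i+n_j}\le K'n_ie_{n_j}\le2K'\delta_{n_j}\longrightarrow0,
\end{align*}
while the other factors have norm at most $K'$. For the remaining term, let $h_j(x)=n^{d/\alpha}a_{n_j}(n^{1/\alpha}x)$. Then $|h_j|\le K'p_{n_j/n}\le Cp$ and $\int|h_j|\to0$. By Lemma \ref{lem:nil},
\begin{align*}
[a_{n_1}*\dots*a_{n_{d+2}}]_n\le C\|h_1*\dots*h_{d+1}\|_*\longrightarrow0.
\end{align*}
Hence $\varepsilon_n\to0$.

\textit{Step 3: the rate.} With $k$ and $l$ as in Step 1, $a_n=a_k*a_l+a_k*p_l+a_l*p_k$. Applying \eqref{eq:tele} twice,
\begin{align}\label{eq:rem}
[a_n-n\,a_1*\mu_{n-1}]_n\le\varepsilon_k\varepsilon_l+3\delta_k\max(\bar\varepsilon_k,\bar\varepsilon_l).
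\end{align}
If $\delta_n=O(r_n)$, this gives $\varepsilon_n\le Cr_n+\varepsilon_l\varepsilon_k$ with $\varepsilon_l\to0$. So $\varepsilon_n=O(r_n)$ by Lemma \ref{lem:rec}. The right-hand side of \eqref{eq:rem} is then $o(r_n)$, which is \eqref{eq:lead}.
\end{proof}

Theorem \ref{thm:main} also makes $\delta_n$ easy to estimate. Let $r_0$ be such that $\Pi=\nu^{r_0}$ is a probability measure. This is the Pareto law with spectral measure proportional to $\sigma$. Put $U=\Pi-\Pi^{*0}$. Then $\mu=\mu'*e^{U}$, where the exponential is taken for convolution and $\mu'$ is infinitely divisible with bounded jumps.

\begin{cor}\label{cor:ex}
(i) Let $f=\Pi*\chi$, where $\chi$ is a bounded, compactly supported probability density with the same mean as $\mu'$. Then $\varepsilon_n=O(n^{-\min(1,(2-\alpha)/\alpha)})$.\\
(ii) Let $|f(x)-p(x)|\le C(1+\|x\|)^{-\kappa}p(x)$, where $0<\kappa<2-\alpha$ and $\alpha+\kappa\ne1$. If $\alpha+\kappa>1$, assume also that $\int x(f-p)(x)dx=0$. Then $\varepsilon_n=O(n^{-\kappa/\alpha})$.
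\end{cor}

\begin{proof}
Let $t$ be large and $\tau=t^{1/\alpha}$. By Theorem \ref{thm:main}, Lemma \ref{lem:small} and scaling,
\begin{align}\label{eq:scaled}
\|\mathbf D^jp_t(x-u)\|\le C\tau^{-j}\left(1+\frac{\|u\|}{\tau}\right)^Np_t(x),\qquad (\nu^\tau+\mu^\tau)*p_t\le \frac Ct\,p_t,
\end{align}
for $j=0,1,2$. Since $p_{n-1}\le Cp_n$, it suffices to bound $|(f-p)*p_t|/p_t$.

(i) As $\Pi\le Cm$ and $\chi\le Cp$, \eqref{eq:dom} holds. Split the integral
\begin{align*}
U*p_t(x)=\int_{\|u\|>r_0}(p_t(x-u)-p_t(x))\,\nu(du)
\end{align*}
at $\|u\|=\tau$, and use Taylor's formula on the inner part. The outer part and the Taylor remainder are both at most $Cp_t(x)/t$. The linear term vanishes if $\alpha=1$, and otherwise it is at most $C(t^{-1}+\tau^{-1})p_t(x)$. Therefore $|U*p_t|\le C(t^{-1}+\tau^{-1})p_t$. Writing $p_t=p_{t/2}*p_{t/2}$, we get
\begin{align*}
|U*U*p_t|\le C(t^{-2}+\tau^{-2})p_t.
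\end{align*}
The measure $\chi-\mu'$ has zero mass, zero mean and moments of all orders, so $|(\chi-\mu')*p_t|\le C\tau^{-2}p_t$. Convolving $p_t$ with $\Pi$, with $\mu'$, or with $e^{sU}$ for $0\le s\le1$, gives at most $Cp_t$. Now
\begin{align*}
f-p=\Pi*(\chi-\mu')-U*U*\mu'*\int_0^1(1-s)e^{sU}ds.
\end{align*}
Hence $\delta_n\le C(n^{-1}+n^{1-2/\alpha})$, and Theorem \ref{thm:clt} applies.

(ii) Let $\iota=1$ if $\alpha+\kappa>1$, and $\iota=0$ otherwise. Then
\begin{align*}
(f-p)*p_t(x)=\int\big(p_t(x-u)-p_t(x)+\iota\langle u;\nabla p_t(x)\rangle\big)(f-p)(u)\,du.
\end{align*}
We have $\int_{\|u\|>r}|f-p|\le Cr^{-\alpha-\kappa}$ and $\iota<\alpha+\kappa<1+\iota$. On $\{\|u\|\le\tau\}$, the bracket is at most $C(\|u\|/\tau)^{1+\iota}p_t(x)$. On $\{\|u\|>\tau\}$, bound its three terms separately, using $|f-p|\le C\tau^{-\kappa}p$ and \eqref{eq:scaled} for the first one. Each contribution is at most $C\tau^{-\alpha-\kappa}p_t(x)$. Hence $\delta_n=O(n^{-\kappa/\alpha})$.
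\end{proof}

\begin{rem}
(i) For $\alpha>1$, the condition on the mean in Corollary \ref{cor:ex} (i) says that $f$ is centered. The factor $\chi$ is there because $\Pi$ has no density when $\sigma$ is singular.\\
(ii) The rate in Corollary \ref{cor:ex} (i) is optimal. Near the origin, $\log(\hat f/\varphi)=\log(\hat\chi/\hat\mu')+\log(1+\hat U)-\hat U$. For $\alpha<1$, the leading term is non-zero and homogeneous of degree $2\alpha$. For $\alpha\ge1$, it is homogeneous of degree $2$, and it vanishes identically for at most one value of the covariance matrix of $\chi$. Outside this exceptional case, $|\hat f(n^{-1/\alpha}\xi)^n-\varphi(\xi)|$ has the stated order for some $\xi$. The rate is then exact even in total variation and, by Pinsker's inequality, its square is exact in relative entropy.
\end{rem}

\section{Applications to Non-Local Dirichlet Forms}\label{sec:forms}
Let $\mu$ be a non-degenerate symmetric $\alpha$-stable law, with L\'evy measure $\nu$. Let $a$ be a symmetric Borel function on $\bbr^d\times\bbr^d$ with $\Lambda^{-1}\le a\le\Lambda$, and let
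\begin{align*}
\mathcal E_a(f,g)=\frac12\int_{\bbr^d}\int_{\bbr^d}(f(x+u)-f(x))(g(x+u)-g(x))\,a(x,x+u)\,\nu(du)\,dx.
\end{align*}
Every symmetric jump measure comparable to the stable one is of this form. Since $\int(1-\cos\langle\xi;u\rangle)\nu(du)\asymp\|\xi\|^\alpha$, $\mathcal E_a$ is a regular Dirichlet form on $L^2(\bbr^d)$ with domain the Sobolev space $H^{\alpha/2}(\bbr^d)$. Let $(Q_t)$ be its semigroup. For $a=1$, $Q_t$ is the convolution with $p_t$.

We use two known results. First, $Q_t1=1$. Indeed, a regular pure-jump Dirichlet form on $L^2(\bbr^d)$ is conservative as soon as its jump kernel $j$ satisfies $\sup_x\int(1\wedge\|x-y\|^2)j(x,dy)<+\infty$ (see \cite{GHM}).

Second, let $\mathcal E^0$ be $\mathcal E_a$ with the jumps restricted to $\|u\|\le1$, and let $(Q^0_s)$ be its semigroup. By Plancherel's formula, $\mathcal E^0$ satisfies the Nash inequality
\begin{align*}
\|f\|_2^{2+2\alpha/d}\le C\left(\mathcal E^0(f,f)+\|f\|_2^2\right)\|f\|_1^{2\alpha/d}.
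\end{align*}
By \cite[Theorem 3.25]{CKS}, $Q^0_s$ then has a kernel such that, for $s\in(0,1]$ and every compactly supported Lipschitz function $\psi$,
\begin{align}\label{eq:cks}
q_s^0(x,y)\le Cs^{-d/\alpha}\exp\left(-|\psi(x)-\psi(y)|+Cs\,\sup_z\int_{\|u\|\le1}\left(e^{|\psi(z+u)-\psi(z)|}-1\right)^2\nu(du)\right)
\end{align}
almost everywhere, with $C$ depending only on $\nu$ and $\Lambda$.

\begin{thm}\label{thm:kkk}
There is $C$, depending only on $\nu$ and $\Lambda$, such that for every $t>0$ the operator $Q_t$ has a kernel $q_t$ with
\begin{align*}
C^{-1}p_t(x-y)\le q_t(x,y)\le C\,p_t(x-y)\quad\text{for almost all }(x,y).
\end{align*}
\end{thm}

\begin{proof}
The class of admissible functions $a$ is invariant under translations and dilations. So it is enough to prove each bound at $t=1$, with constants depending only on $\nu$ and $\Lambda$. All inequalities between kernels hold almost everywhere.

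\textit{Step 1: upper bound.} If $\psi$ is $\lambda$-Lipschitz, the supremum in \eqref{eq:cks} is at most $Ce^{3\lambda}$. Take $\lambda=1+\frac13\log(1/s)$ and optimize over a countable family of such $\psi$. This gives
\begin{align}\label{eq:trunc}
q_s^0(x,y)\le Cs^{\|x-y\|/3-d/\alpha}\,e^{-\|x-y\|},\quad 0<s\le1.
\end{align}
Use $Q_s^01\le1$ on $\{\|x-z\|\le3d/\alpha\}$ and \eqref{eq:trunc} elsewhere. It follows that $\int q^0_s(x,z)(1+\|x-z\|)^Ndz\le C$, uniformly in $x$ and in $s\le1$.

Let $Jf(x)=\int_{\|u\|>1}f(x+u)a(x,x+u)\nu(du)$, so that $Jf\le\Lambda\,m*f$ for $f\ge0$. Suppose that a positivity preserving operator $T$ has a kernel bounded by $\eta\,p(x-y)$. By \eqref{eq:harnack} and $m*p\le Cp$, both $Q_s^0T$ and $JT$ have kernels bounded by $C_1\eta\,p(x-y)$. Taking adjoints, so do $TQ_s^0$ and $TJ$.

The generator of $(Q_t)$ is that of $(Q_t^0)$, plus $J$, minus the multiplication by the bounded function $J1\ge0$. Dropping this last term and using the perturbation series, we get, on non-negative functions,
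\begin{align*}
Q_1\le\sum_{k\ge0}\ \int_{s_0+\dots+s_k=1}Q^0_{s_0}JQ^0_{s_1}\cdots JQ^0_{s_k}\,ds_1\cdots ds_k.
\end{align*}
In the $k$-th integrand, some $s_j$ is at least $1/(k+1)$. By \eqref{eq:trunc} and \eqref{eq:harnack}, $q^0_{s_j}(x,y)\le C(k+1)^{d/\alpha}p(x-y)$. Multiplying by the other $2k$ factors one at a time,
\begin{align*}
q_1(x,y)\le C\sum_{k\geq 0}\frac{(k+1)^{d/\alpha}C_1^{2k}}{k!}\,p(x-y)\le Cp(x-y).
\end{align*}
By scaling, the upper bound holds for all $t$.

\textit{Step 2: lower bound near the diagonal.} We use a variant of Nash's logarithmic argument (see \cite{Nash} and, for jump processes, \cite{BBCK}). Fix $\varrho\geq 1$, on which the constants of this step may depend. Let $f$ and $g$ be bounded probability densities carried by $B(0,\varrho)$.

For $t\in[1/2,2]$, $Q_tf$ is a probability density, and $Q_tf\le Cp$ by Step 1 and Theorem \ref{thm:main}. Hence there are $R$ and $c_0>0$ such that
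\begin{align}\label{eq:mass}
\operatorname{Leb}\{x\in B(0,R):Q_tf(x)\ge c_0\}\ge c_0,\quad t\in[1/2,2].
\end{align}
For the same reason, the set $E=\{x\in B(0,R):Q_1g(x)\ge c_0\}$ has measure at least $c_0$.

Let $\pi$ be the normalized restriction of $\nu$ to $\{1<\|u\|<2\}$. By non-degeneracy, the symmetric measure $\pi^{*d}$ has a non-zero absolutely continuous part. So $\pi^{*2d}$ dominates a multiple of Lebesgue measure near the origin, and some power $\pi^{*n}$ does so on $B(0,2R)$. The Cauchy--Schwarz inequality along the $n$ steps gives, for all bounded Borel $v$,
\begin{align}\label{eq:poinc}
\iint_{B(0,R)^2}(v(x)-v(y))^2dxdy\le C\int_{B(0,R+2n)}\int(v(x+u)-v(x))^2\pi(du)\,dx.
\end{align}
Let $\phi\in\mathcal C_c^\infty(\bbr^d)$ take values in $[0,1]$ and equal $1$ on $B(0,R+2n+2)$. For $0<\epsilon<c_0/2$, put
\begin{align*}
v_t=\log(Q_tf+\epsilon),\qquad G(t)=\int\phi^2v_t\,dx.
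\end{align*}
The function $\phi^2/(Q_tf+\epsilon)$ belongs to $H^{\alpha/2}$, and $G'(t)=-\mathcal E_a(Q_tf,\phi^2/(Q_tf+\epsilon))$. With $y=x+u$ and $\omega=v_t(y)-v_t(x)$, the integrand of this expression is
\begin{align*}
\phi(x)^2e^{\omega}+\phi(y)^2e^{-\omega}-\phi(x)^2-\phi(y)^2.
\end{align*}
This is always at least $-(\phi(x)-\phi(y))^2$, and it is at least $\omega^2$ when $\phi(x)=\phi(y)=1$. By \eqref{eq:poinc},
\begin{align}\label{eq:nash}
G'(t)\ge c\iint_{B(0,R)^2}(v_t(x)-v_t(y))^2dxdy-C.
\end{align}
Suppose that $\{x\in E:Q_tf(x)\le\epsilon\}$ has measure at least $c_0/2$ for every $t\in[1,2]$. Then \eqref{eq:mass} and \eqref{eq:nash} give $G(2)-G(1)\ge c\log^2(c_0/(2\epsilon))-C$. On the other hand, $0\le Q_tf\le C$ gives $G(2)-G(1)\le C\log(C/\epsilon)$. We fix $\epsilon$, independently of $f$, $g$ and $a$, so small that these two bounds are incompatible.

Thus, for some $t\in[1,2]$, the set $E'=\{x\in E:Q_tf(x)>\epsilon\}$ has measure at least $c_0/2$. Then
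\begin{align*}
\int gQ_4f=\int(Q_1g)\,Q_{3-t}(Q_tf)\ge c_0\,\epsilon\,\|Q_{(3-t)/2}\bbone_{E'}\|_2^2\ge c.
\end{align*}
The last inequality is \eqref{eq:mass}, applied to $\bbone_{E'}/\operatorname{Leb}(E')$ with $R$ in place of $\varrho$. Hence $q_4\ge c$ on $B(0,\varrho)^2$. Since $\varrho$ is arbitrary, translation and scaling give
\begin{align}\label{eq:near}
q_s(x,y)\ge c\,\bbone_{B(0,1)}(x-y),\qquad \frac1{2d+2}\le s\le1.
\end{align}

\textit{Step 3: inserting $d$ jumps.} In the stable case, $m(du)=(1\wedge\|u\|)^{1+\alpha}\nu(du)$. Let
\begin{align*}
a'(x,y)=a(x,y)-\frac{(1\wedge\|x-y\|)^{1+\alpha}}{2\Lambda}.
\end{align*}
This function is admissible with constant $2\Lambda$, so its semigroup $(Q'_s)$ satisfies \eqref{eq:near}. Let $M$ be the convolution with $m$. The generator of $(Q_t)$ is that of $(Q'_t)$ plus $(M-m(\bbr^d))/(2\Lambda)$. Keeping only the term of order $d$ in the perturbation series,
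\begin{align*}
Q_1\ge \frac{e^{-m(\bbr^d)/(2\Lambda)}}{(2\Lambda)^{d}}\int_{s_0+\dots+s_d=1}Q'_{s_0}MQ'_{s_1}\cdots MQ'_{s_d}\,ds_1\cdots ds_d.
\end{align*}
Restrict the integral to the set where all $s_j\ge1/(2d+2)$, and apply \eqref{eq:near}. Since $\bbone_{B(0,1)}^{*(d+1)}\ge c\bbone_{B(0,1)}$, we obtain
\begin{align*}
q_1(x,y)\ge c\,m^{*d}(B(x-y,1))\ge c\,p(x-y),
\end{align*}
where the last inequality is \eqref{eq:main}.
\end{proof}

\appendix
\section{Appendix}
In the first two lemmas, $\mu$ satisfies (D), (S) and (R), and $\|\cdot\|_*$ is the norm introduced in Section \ref{sec:clt}.

\begin{lem}\label{lem:small}
For $0<s\le1$, $\|\bbone_{\{\|u\|>1\}}\,\mu_s\|_*\le Cs$.
\end{lem}

\begin{proof}
By \eqref{eq:split}, the measure in question is at most $\bbone_{\{\|u\|>1\}}\gamma_s+\gamma_s*\sum_{k\ge1}s^km^{*k}/k!$. The cumulants of $\gamma_s$ are finite and linear in $s$. So $\int\|u\|^{2n}\gamma_s(du)\le C_ns$ for every $n\ge1$. By \eqref{eq:norm}, $\|\gamma_s\|_*\le C$ and $\|\bbone_{\{\|u\|>1\}}\gamma_s\|_*\le Cs$. The series has norm at most $e^{s\|m\|_*}-1\le Cs$.
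\end{proof}

\begin{lem}\label{lem:nil}
For every $\epsilon>0$, there is $\eta>0$ with the following property. If $|h_j|\le p$ and $\int|h_j|\le\eta$ for $1\le j\le d+1$, then $\|h_1*\dots*h_{d+1}\|_*\le\epsilon$.
\end{lem}

\begin{proof}
Let $\Sigma=\sum_{k=0}^dm^{*k}$, $\gamma=\gamma_1$ and $R\ge1$. A sum of at most $d+1$ vectors has norm larger than $(d+1)R$ only if one of them has norm larger than $R$. So Theorem \ref{thm:main} (i) gives
\begin{align*}
\mu^{(d+1)R}\le C\,\gamma^R*\Sigma+C\,m^R*\gamma*\Sigma.
\end{align*}
Hence $|h_j|\le\rho_j+C\,m^R*\gamma*\Sigma$, where $\rho_j=|h_j|\bbone_{\{\|u\|\le(d+1)R\}}+C\,\gamma^R*\Sigma$. By \eqref{eq:norm},
\begin{align*}
\|\rho_j\|_*\le\vartheta:=CR^N\eta+C\int_{\|u\|>R}(1+\|u\|)^N\gamma(du),
\end{align*}
while $\|m^R*\gamma*\Sigma\|_*\le C$ uniformly in $R$. Expand the convolution of these $d+1$ upper bounds. When $\vartheta\le1$, every term containing some $\rho_j$ has norm at most $C\vartheta$. By \eqref{eq:sat}, the remaining term has norm at most $C\|(m^R)^{*(d+1)}\|_*\le Cm^R(\bbr^d)$. Choose first $R$ large and then $\eta$ small.
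\end{proof}

\begin{lem}\label{lem:rec}
Let $(r_n)$ be regular. Let $x_n,y_n,\eta_n\geq 0$ satisfy $\eta_n\to0$ and $x_n\le y_n+\eta_n\max(x_{\lfloor n/2\rfloor},x_{\lceil n/2\rceil})$ for $n\ge2$. Then $\limsup x_n/r_n\le\limsup y_n/r_n$.
\end{lem}

\begin{proof}
We may assume that $y_n/r_n$ is bounded. The sequence $z_n=x_n/r_n$ satisfies $z_n\le y_n/r_n+C\eta_n\max_{j<n}z_j$. Since $C\eta_n\le1/2$ for large $n$, $(z_n)$ is bounded, by induction. The last term therefore tends to $0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACDH} H. Adrat, L. Coutin, L. Decreusefond and L. Huang. Additive LePage representation and consequences. arXiv:2612.05663, 2026.
\bibitem{Ar23} B. Arras. Some notes on quantitative generalized CLTs with self-decomposable limiting laws by spectral methods. arXiv:2305.14995, 2023.
\bibitem{AH19} B. Arras and C. Houdr\'e. On Stein's method for multivariate self-decomposable laws. arXiv:1907.10050, 2019.
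\bibitem{AH22} B. Arras and C. Houdr\'e. On some operators associated with non-degenerate symmetric $\alpha$-stable probability measures. \emph{Potential Anal.}, 2022.
\bibitem{BBCK} M. T. Barlow, R. F. Bass, Z.-Q. Chen and M. Kassmann. Non-local Dirichlet forms and symmetric jump processes. \emph{Trans. Amer. Math. Soc.} 361, 2009.
\bibitem{BL} R. F. Bass and D. A. Levin. Transition probabilities for symmetric jump processes. \emph{Trans. Amer. Math. Soc.} 354, 2002.
\bibitem{BCG13} S. G. Bobkov, G. P. Chistyakov and F. G\"otze. Convergence to stable laws in relative entropy. \emph{J. Theoret. Probab.} 26, 2013.
\bibitem{BCG19} S. G. Bobkov, G. P. Chistyakov and F. G\"otze. R\'enyi divergence and the central limit theorem. \emph{Ann. Probab.} 47, 2019.
\bibitem{BS} K. Bogdan and P. Sztonyk. Estimates of the potential kernel and Harnack's inequality for the anisotropic fractional Laplacian. \emph{Studia Math.} 181, 2007.
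\bibitem{CKS} E. A. Carlen, S. Kusuoka and D. W. Stroock. Upper bounds for symmetric Markov transition functions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23, 1987.
\bibitem{CNXY} P. Chen, I. Nourdin, L. Xu and X. Yang. Multivariate stable approximation by Stein's method. \emph{J. Theoret. Probab.} 37, 2024.
\bibitem{CK} Z.-Q. Chen and T. Kumagai. Heat kernel estimates for stable-like processes on $d$-sets. \emph{Stochastic Process. Appl.} 108, 2003.
\bibitem{CW} G. Christoph and W. Wolf. \emph{Convergence Theorems with a Stable Limit Law}. Akademie Verlag, 1992.
\bibitem{Ent} Entropy bounds for the multivariate stable central limit theorem. arXiv:2612.26019, 2026.
\bibitem{GH} P. G{\l}owacki and W. Hebisch. Pointwise estimates for densities of stable semigroups of measures. \emph{Studia Math.} 104, 1993.
\bibitem{GHM} A. Grigor'yan, X. Huang and J. Masamune. On stochastic completeness of jump processes. \emph{Math. Z.} 271, 2012.
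\bibitem{Ha} P. Hall. Two-sided bounds on the rate of convergence to a stable law. \emph{Z. Wahrsch. Verw. Gebiete} 57, 1981.
\bibitem{Hi} S. Hiraba. Asymptotic estimates for densities of multi-dimensional stable distributions. \emph{Tsukuba J. Math.} 27, 2003.
\bibitem{KS} K. Kaleta and P. Sztonyk. Estimates of transition densities and their derivatives for jump L\'evy processes. \emph{J. Math. Anal. Appl.} 431, 2015.
\bibitem{KKK} M. Kassmann, K.-Y. Kim and T. Kumagai. Heat kernel bounds for nonlocal operators with singular kernels. \emph{J. Math. Pures Appl.} 164, 2022.
\bibitem{LXY} X. Li, L. Xu and H. Yang. Stable central limit theorem in total variation distance. \emph{J. Theoret. Probab.}, 2025.
\bibitem{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80, 1958.
\bibitem{Pi} J. Picard. Density in small time for L\'evy processes. \emph{ESAIM Probab. Statist.} 1, 1997.
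\bibitem{PT} W. E. Pruitt and S. J. Taylor. The potential kernel and hitting probabilities for the general stable process in $\bbr^N$. \emph{Trans. Amer. Math. Soc.} 146, 1969.
\bibitem{S} K. Sato. \emph{L\'evy Processes and Infinitely Divisible Distributions}. Cambridge University Press, 1999.
\bibitem{W} T. Watanabe. Asymptotic estimates of multi-dimensional stable densities and their applications. \emph{Trans. Amer. Math. Soc.} 359, 2007.
\end{thebibliography}
\end{document}
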